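# Pairwise Intersections Inside a Query Range: Breaking the $n^2/m$ Trade-off

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider data structures that store $n$ axis-aligned boxes in $\mathbb R^d$ and report, for a query box $Q$, the $k$ pairs of boxes that intersect inside $Q$. In $\mathbb R^3$ the known structures need about $n^2/m$ storage to reach query time $O((m+k)\operatorname{polylog} n)$, and de Berg, Gudmundsson and Mehrabi asked whether this can be improved. We improve the trade-off by a polynomial factor at every interior point and in every fixed dimension. For each $0<\tau<1$ there is a $\gamma>0$ such that $O(n^{2-\tau-\gamma})$ storage suffices for query time $O(n^\tau+k\operatorname{polylog} n)$. The same bounds hold for reporting the intersection of two preprocessed sets. With query time $O(n^\tau+k)$ we still save a factor $2^{(\log n)^{\Omega(1)}}$, which disproves the Strong SetIntersection Conjecture of Goldstein, Kopelowitz, Lewenstein and Porat.

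## 1 Introduction

In classical range searching, each input object is reported or ignored independently of the others. De Berg, Gudmundsson and Mehrabi [4] studied a problem whose answers are pairs: given a query box $Q$, find all pairs $o_i,o_j$ from a set $\mathcal O$ of $n$ objects such that $o_i\cap o_j\cap Q\neq\emptyset$. For axis-aligned rectangles in the plane they obtained near-linear storage with polylogarithmic time per answer. Oh and Ahn [18] then reached query time $O(\log n+k)$ with $O(n\log n)$ storage, where $k$ is the number of answers.

Boxes in $\mathbb R^3$ are much harder. The structure of [4] has $O(n^{3/2}\log n)$ storage and $O((\sqrt n+k)\operatorname{polylog} n)$ query time. More generally, it offers storage $O((n^2/m)\operatorname{polylog} n)$ for query time $O((m+k)\operatorname{polylog} n)$. Improving this is the first open problem of that paper. The structures of [18] lie on the same curve for $d=3$, and above it for $d>3$.

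There was good reason to expect the curve to be optimal, because the problem contains *set intersection*: store sets $S_1,S_2,\dots$ of total size $N$ so that any $S_i\cap S_j$ can be reported quickly. To see this, represent each $z\in S_i$ by two long segments at height $z$, one along $x=i$ and one along $y=i$, and query with the vertical segment above $(i,j)$.

For set intersection, query time $O(m+k)$ is easy to achieve with $O(N^2/m)$ storage: tabulate the answers for sets of more than $m$ elements, and scan the other sets. The Strong SetIntersection Conjecture of Goldstein et al. [12] states that this is optimal up to polylogarithmic factors. On a pointer machine, Afshani and Nielsen [1] proved a lower bound of $N^{2-o(1)}/m$. Less storage was known to suffice only when the query time is not additive in $k$, as in the $O(\sqrt{N(k+1)})$ bound of Cohen and Porat [6]. So the question is whether one can store far fewer than all answers and still retrieve them at almost no cost per answer.

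We show that one can. Fix $d$, $0<\tau<1$, and any

$$\gamma<\gamma_0(\tau):=\min\left(\frac{\tau}{114},\ \frac{1-\tau}{1961}\right).$$

For boxes in $\mathbb R^d$ we obtain $O(n^{2-\tau-\gamma})$ storage with $O(n^\tau+k\operatorname{polylog} n)$ query time. For example, $O(n^{1.4998})$ storage suffices for query time $O(\sqrt n+k\operatorname{polylog} n)$. We also obtain query time $O(n^\tau+k)$ with $O(n^{2-\tau}/2^{(\log n)^\varepsilon})$ storage, for an absolute constant $\varepsilon>0$. Both results hold for set intersection, and the second one refutes the conjecture as stated.

The last question of [4] concerns lines of two slopes and vertical query lines. For integer inputs we give a structure of subquadratic size that reports the intersections on the query line in sublinear time plus polylogarithmic time per answer.

All of this rests on a way to compress tables of inner products. The closest earlier result, which inspired ours, is the data structure of Alman and Vassilevska Williams [2, Theorem 3] from their refutation of the 3SUM hypothesis. It represents a thin matrix product in polynomially less space than its number of entries, but spends polynomial time on each entry retrieved. That is too slow for a query time that is additive in $k$.

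Our construction is different and retrieves a batch of entries in polylogarithmic amortized time. We store sums of answers to different queries and cancel the unwanted terms, as in coded caching [16]. The terms are arranged by a Nisan–Wigderson design [17], so that the unwanted ones add up to a single thin matrix product.

We work on a word RAM with $w=\Theta(\log n)$ bits per word, where $n$ is the input size, and we count storage in words. Coordinates of boxes are only compared. Query bounds are worst-case, and preprocessing takes expected polynomial time.

## 2 Batched inner products

Let $R=\mathbb F_2^w$ be the ring of machine words, with bitwise XOR as addition and bitwise AND as multiplication. Let $t=2^\ell$, where $\ell$ is a sufficiently large integer.

In this section we are given $\mu$ arrays $x_1,\dots,x_\mu$. Each has $M$ *positions*, and position $p$ holds a vector $x_i(p)\in R^D$, where $D\le t^3$. A query $(i,j)$ asks for all $M$ inner products $\langle x_i(p),x_j(p)\rangle$. Tabulating the answers takes $\mu^2M$ words, and computing them from scratch takes $MD$ time. We will save a factor $t$ in storage while keeping the query time close to $M$.

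We use the following result of Coppersmith [7], in the form given by Williams [20, Lemma 2.3].

**Fact 1.** *For large $\Delta$, the product of a $\Delta\times\lfloor\Delta^{0.17}\rfloor$ matrix and a $\lfloor\Delta^{0.17}\rfloor\times\Delta$ matrix over $\mathbb F_2$ can be computed by an explicit sequence of $\Delta^2\operatorname{polylog}\Delta$ additions and multiplications.*

Executed on words, the same sequence multiplies matrices over $R$.

**Labels.** Put
$$\Delta:=t^{56},\qquad L:=2016\,\ell,\qquad K:=2^L/\Delta=t^{1960},\qquad \nu:=8t^{3.22}.$$
We need a weak design in the sense of Raz, Reingold and Vadhan [19]. The standard probabilistic proof of the next lemma is in Appendix A.

**Lemma 1.** *There are sets $Z_1,\dots,Z_t\subseteq\{1,\dots,L\}$, each of size $56\ell$, such that $\sum_{a'\neq a}2^{|Z_a\cap Z_{a'}|}\le\nu$ for every $a$. They can be found in expected time polynomial in $t$.*

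A *label* is a string $e\in\{0,1\}^L$. Let $\mathrm{in}_a(e)$ be its restriction to $Z_a$, and $\mathrm{out}_a(e)$ its restriction to the complement of $Z_a$. These take $\Delta$ and $K$ values, respectively, and for each $a$ the map $e\mapsto(\mathrm{in}_a(e),\mathrm{out}_a(e))$ is a bijection.

**A single tile.** We first treat a *tile*, which consists of $K$ arrays $x_u$ and $K$ arrays $y_v$, each with $t^2\Delta^2=t^{114}$ positions. A query selects one $x_u$ and one $y_v$. We regard $u$ and $v$ as strings of $1960\ell$ bits. We name the positions by tuples $(a,\sigma,b,\sigma')$, where $1\le a,b\le t$ and $\sigma,\sigma'\in\{0,1\}^{56\ell}$.

For labels $e,f$ and $1\le a,b\le t$ define
$$F_{ab}(e,f):=\big\langle x_{\mathrm{out}_a(e)}(p),\ y_{\mathrm{out}_b(f)}(p)\big\rangle,\qquad\text{where } p=(a,\mathrm{in}_a(e),b,\mathrm{in}_b(f)).$$
This arranges the answers to all queries into $t\times t$ matrices $F(e,f)$, one for each pair of labels, with every answer appearing once. Of each matrix we keep only its row sums, its column sums and its total:
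$$\mathrm{Row}_a(e,f):=\sum_b F_{ab}(e,f),\qquad \mathrm{Col}_b(e,f):=\sum_a F_{ab}(e,f),\qquad \mathrm{Tot}(e,f):=\sum_{a,b}F_{ab}(e,f).$$
These take $(2t+1)K^2\Delta^2$ words, compared with $t^2K^2\Delta^2$ for the answers. We also keep the input arrays. By inclusion–exclusion,
$$F_{ab}=\mathrm{Row}_a+\mathrm{Col}_b-\mathrm{Tot}+G_{ab},\qquad\text{where } G_{ab}:=\sum_{a'\ne a}\ \sum_{b'\ne b}F_{a'b'}. \tag{1}$$

Consider a query $(u,v)$, and fix $a$ and $b$. Let
$$E:=\{e:\mathrm{out}_a(e)=u\},\qquad E':=\{f:\mathrm{out}_b(f)=v\}.$$
Both sets have size $\Delta$. The values of $F_{ab}$ on $E\times E'$ are exactly the requested inner products at the positions $(a,\cdot,b,\cdot)$. The query procedure therefore performs two steps for every pair $a,b$.

1. Compute the $\Delta\times\Delta$ matrix of the values $G_{ab}(e,f)$ with $e\in E$ and $f\in E'$.
2. For each such $e,f$, read three stored words and obtain $F_{ab}(e,f)$ from (1).

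Each entry in Step 1 is a sum of $(t-1)^2$ inner products. The key observation is that all these inner products come from very few positions.

**Lemma 2.** *The matrix in Step 1 can be computed in $\Delta^2\ell^{O(1)}$ time.*

*Proof.* Define
$$P:=\{(a',\mathrm{in}_{a'}(e)): a'\ne a,\ e\in E\},\qquad P':=\{(b',\mathrm{in}_{b'}(f)): b'\ne b,\ f\in E'\}.$$
The labels in $E$ agree outside $Z_a$, so $\mathrm{in}_{a'}$ takes $2^{|Z_a\cap Z_{a'}|}$ values on $E$. Lemma 1 gives $|P|\le\nu$, and likewise $|P'|\le\nu$.

Each $p=(a',\sigma,b',\sigma')\in P\times P'$ is a position. For such $p$ and $1\le c\le D$, set
$$X[e,(p,c)]:=\begin{cases}x_{\mathrm{out}_{a'}(e)}(p)_c&\text{if }\mathrm{in}_{a'}(e)=\sigma,\\0&\text{otherwise,}\end{cases}$$
$$Y[(p,c),f]:=\begin{cases}y_{\mathrm{out}_{b'}(f)}(p)_c&\text{if }\mathrm{in}_{b'}(f)=\sigma',\\0&\text{otherwise.}\end{cases}$$
Fix $e\in E$ and $f\in E'$. For given $a'\ne a$ and $b'\ne b$, only the position $(a',\mathrm{in}_{a'}(e),b',\mathrm{in}_{b'}(f))$ contributes to $(XY)[e,f]$. Its contribution, summed over $c$, is $F_{a'b'}(e,f)$. Hence $(XY)[e,f]=G_{ab}(e,f)$.

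For large $t$, the inner dimension of this product is at most
$$\nu^2D\le 64\,t^{9.44}\le t^{9.52}=\Delta^{0.17}.$$
We can list $P$ and $P'$ in $t\Delta\,\ell^{O(1)}$ time, and then fill in $X$ and $Y$ from the input arrays in $\Delta^{1.17}\ell^{O(1)}$ time. The lemma follows from Fact 1. $\square$

Covering the input by tiles gives the main result of this section.

**Theorem 1.** *Let $\mu\ge t^{1960}$, $M\ge t^{114}$ and $D\le t^3$. Then $\mu$ arrays of $M$ vectors from $R^D$ can be stored in $O(\mu^2M/t)$ words such that, for any $i,j$, the $M$ inner products $\langle x_i(p),x_j(p)\rangle$ can be computed in $O(M\ell^{c_0})$ time. Here $c_0$ is an absolute constant.*

*Proof.* Pad with zeros so that $K$ divides $\mu$ and $t^{114}$ divides $M$; this at most doubles each. Split the arrays into groups of $K$ and the positions into groups of $t^{114}$. Build a tile for each ordered pair of array groups and each position group.

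The stored sums take $O(\mu^2M/t)$ words. The input is stored once, in $O(\mu MD)$ words, which is within the bound because $\mu\ge t^4$. The design and the operation sequence of Fact 1 take $O(M)$ words.

A query visits $M/(t^2\Delta^2)$ tiles. In each it handles $t^2$ pairs $a,b$, and by Lemma 2 each pair takes $\Delta^2\ell^{O(1)}$ time. $\square$

## 3 Set intersection

We now use Theorem 1 to retrieve a sketch of an intersection, from which almost all its elements can be decoded. The few remaining elements are stored explicitly. We begin with sets that are at most $t$ times as large as a given bound on the output size.

### 3.1 Sets of bounded size

Suppose we have $\mu\ge t^{1960}$ sets, each of size at most $t\kappa$, where $\kappa\ge t^{114}w$ is an integer. Call a pair $S,S'$ *admissible* if $|S\cap S'|\le\kappa$. Only admissible pairs will be queried.

**The sketch.** Put $\beta:=\lceil\kappa/\ell\rceil$, $D:=t^3-1$ and $r:=6\ell$. We use syndrome decoding of the binary BCH code of length $D$ that corrects $r$ errors; see Dodis et al. [8]. The root finding it requires can be done deterministically in characteristic 2.

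**Fact 2.** *There are explicit vectors $h_1,\dots,h_D\in\mathbb F_2^{18\ell^2}$ such that any $C\subseteq\{1,\dots,D\}$ with $|C|\le r$ can be recovered from $\sum_{c\in C}h_c$ in $\ell^{O(1)}$ time.*

Assign each element of the universe, independently and uniformly, to a *cell* $(j,c)\in\{1,\dots,\beta\}\times\{1,\dots,D\}$. The cells with first coordinate $j$ form *bucket* $j$. A set *occupies* the cells of its elements.

For a set $S$ and an index $c$, form a bit string $W_{S,c}$ of $\beta$ fields with $18\ell^2$ bits each. Field $j$ equals $h_c$ if $S$ occupies $(j,c)$, and it is zero otherwise. The *sketch* of $S,S'$ is
$$\bigoplus_{c=1}^D\ \big(W_{S,c}\wedge W_{S',c}\big).$$
Its $j$-th field is the sum of $h_c$ over the cells $(j,c)$ occupied by both sets.

Cut each string into $M:=\lceil18\ell^2\beta/w\rceil$ words. Let $x_S(p)\in R^D$ consist of the $p$-th words of $W_{S,1},\dots,W_{S,D}$. Then the $p$-th word of the sketch is $\langle x_S(p),x_{S'}(p)\rangle$. Note that $M\ge t^{114}$ and $M=O(\kappa\ell/w)$.

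**The data structure.** There are three components.

- $\mathcal D_1$ is the structure of Theorem 1 on the arrays $x_S$.
- $\mathcal D_2$ has two constant-time dictionaries [11] for each set $S$. One tests membership in $S$. The other maps each cell containing exactly one element of $S$ to that element.
- $\mathcal D_3$ lists, for each admissible ordered pair $S,S'$, the elements of $S\cap S'$ that Step 2 below does not report.

A query with $S,S'$ runs in three steps.

1. Compute the sketch using $\mathcal D_1$.
2. Run the decoder of Fact 2 on each field $j$. Skip the field if the decoder does not return a set of at most $r$ indices within its time bound. For each returned index $c$, look up the cell $(j,c)$ in the dictionary of $S$. If this yields an element that belongs to $S'$, report it.
3. Report the list stored for $S,S'$ in $\mathcal D_3$.

Step 2 reports only distinct elements of $S\cap S'$, so the procedure is correct for every assignment of cells. The randomness only affects the size of $\mathcal D_3$.

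**Lemma 3.** *Let $S,S'$ be admissible and let $z\in S\cap S'$. Step 2 fails to report $z$ with probability $O(\ell^2/t)$.*

*Proof.* Condition on the cell $(j,c)$ of $z$. We consider three bad events, and use that $\kappa/\beta\le\ell$.

*Event A:* another element of $S$ lies in $(j,c)$. This has probability at most $t\kappa/(\beta D)\le t\ell/D$.

*Event B:* two distinct elements $y\in S\setminus\{z\}$ and $y'\in S'\setminus\{z\}$ share a cell of bucket $j$. This has probability at most $(t\kappa)^2/(\beta^2D)\le t^2\ell^2/D$.

*Event C:* at least $r$ elements of $(S\cap S')\setminus\{z\}$ lie in bucket $j$. This has probability at most $\binom{\kappa}{r}\beta^{-r}\le(\mathrm e\ell/r)^r\le t^{-6}$.

The probabilities sum to $O(\ell^2/t)$. Suppose none of the events occurs. Since B does not occur, every cell of bucket $j$ occupied by both sets contains an element of $S\cap S'$. Since C does not occur, there are at most $r$ such cells, so the decoder finds them all, including $(j,c)$. Since A does not occur, the lookup of $(j,c)$ returns $z$. $\square$

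**Lemma 4.** *Any $\mu\ge t^{1960}$ sets of size at most $t\kappa$, where $\kappa\ge t^{114}w$, can be stored in $O(\mu^2\kappa\ell^2/t)$ words such that the intersection of an admissible pair can be reported in $\kappa\,\ell^{O(1)}$ time. Moreover, there is an absolute constant $0<\varepsilon_0\le1/3$ such that, if $\ell\le w^{\varepsilon_0}$, an extra table of $2^{O(\ell^2)}$ words reduces the query time to $O(\kappa)$.*

*Proof.* The structure $\mathcal D_1$ has size $O(\mu^2M/t)$ and $\mathcal D_2$ has size $O(\mu t\kappa)$, both within the bound. By Lemma 3, the expected size of $\mathcal D_3$ is $O(\mu^2+\mu^2\kappa\ell^2/t)=O(\mu^2\kappa\ell^2/t)$. We repeat the random choice until the size is at most twice this bound.

Step 1 takes $O(M\ell^{c_0})=O(\kappa\ell^{c_0+1}/w)$ time. Step 2 takes $\beta\ell^{O(1)}$ time for decoding and $O(\beta r)=O(\kappa)$ time for the lookups. Step 3 takes $O(\kappa)$ time.

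For the second claim take $\varepsilon_0:=\min(1/3,\,1/(c_0+1))$. Then Step 1 takes $O(\kappa)$ time. A field now has $O(w)$ bits, so it can be extracted in constant time. We tabulate the output of the decoder on all $2^{18\ell^2}$ possible fields, after which Step 2 takes $O(\beta r)=O(\kappa)$ time. $\square$

### 3.2 The general case

Now take any family of sets of total size $N$, and an integer parameter $m$. Let $t=2^\ell$ satisfy
$$t^{114}w\le m\qquad\text{and}\qquad t^{1961}\le N/m. \tag{2}$$
Call a set *small* if it has at most $m$ elements, *large* if it has more than $tm$ elements, and *medium* otherwise. Each set gets a membership dictionary. We also keep a directory with an entry for each pair of non-small sets. Together these take $O(N+(N/m)^2)$ storage, which is $O(N^2/(mt))$ by (2). There are three types of queries.

**Type (i): one set is small.** We scan the small set and look up its elements in the other one. This takes $O(m)$ time.

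**Type (ii): neither set is small, and one is large.** The directory points to an explicit list of the answer. There are at most $N/(tm)$ large sets, and the intersections of one of them with all sets have total size at most $N$. So these lists take $O(N^2/(mt))$ storage.

**Type (iii): both sets are medium.** For $\kappa=m,2m,4m,\dots,tm$, let $\mathcal F_\kappa$ consist of the medium sets with more than $\kappa/2$ elements. Add empty sets so that $\mathcal F_\kappa$ has exactly $\lceil2N/\kappa\rceil$ members. This number is at least $t^{1960}$ by (2), and all members have size at most $tm\le t\kappa$. We can thus store each $\mathcal F_\kappa$ using Lemma 4, in total storage
$$\sum_\kappa O\!\left(\frac{N^2\ell^2}{\kappa t}\right)=O\!\left(\frac{N^2\ell^2}{mt}\right).$$
For two medium sets with $k$ common elements, the directory records the smallest of these $\kappa$ with $\kappa\ge k$. Either $\kappa=m$ or $k>\kappa/2$. In both cases the two sets form an admissible pair in $\mathcal F_\kappa$, and $\kappa\le m+2k$.

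It remains to choose $t$.

**Theorem 2.** *Fix $0<\tau<1$ and $0<\gamma<\gamma_0(\tau)$, and let $m=N^{\tau+o(1)}$. A family of sets of total size $N$ can be stored such that the $k$ common elements of any two of its sets can be reported*

*(a) in $O(m+k\operatorname{polylog} N)$ time, using $O(N^{2-\gamma}/m)$ storage; or*

*(b) in $O(m+k)$ time, using $O\big(N^2/(m\,2^{(\log N)^\varepsilon})\big)$ storage, where $\varepsilon>0$ is an absolute constant.*

*In particular, the Strong SetIntersection Conjecture is false.*

*Proof.* The structure above has $O(N^2\ell^2/(mt))$ storage and $(m+k)\ell^{O(1)}$ query time.

For (a), pick $\gamma<\gamma'<\gamma_0(\tau)$ and a power of two $t=\Theta(N^{\gamma'})$. Build the structure with $\lceil m/\log^C N\rceil$ in place of $m$, for a sufficiently large constant $C$. Condition (2) holds for large $N$, and the gap between $\gamma$ and $\gamma'$ absorbs the logarithmic factors in the storage.

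For (b), take $\ell=\lfloor w^{\varepsilon_0}\rfloor$. Then $t=N^{o(1)}$, so (2) holds for large $N$. The second part of Lemma 4 gives query time $O(m+k)$, with an extra table of size $N^{o(1)}$. The storage bound follows with $\varepsilon=\varepsilon_0/2$. $\square$

## 4 Intersections inside a query range

### 4.1 Axis-aligned boxes

Let $\mathcal O=\{o_1,\dots,o_n\}$ be a set of closed axis-aligned boxes in $\mathbb R^d$. Three intervals that meet pairwise have a common point, so the same is true for three boxes. Hence two intersecting boxes intersect inside $Q$ exactly when each of them meets $Q$. We combine this with the standard partition of the intersecting pairs into bicliques; see for instance [5].

**Bicliques.** Map $o_i$ to the point in $\mathbb R^{2d+1}$ formed by its $2d$ coordinates and its index $i$. Build a range tree on these points, and put $\lambda:=\log^{2d+1}n$. Each box belongs to $O(\lambda)$ canonical subsets. The boxes whose points lie in a given orthogonal range form a disjoint union of $O(\lambda)$ canonical subsets, which can be found in $O(\lambda)$ time.

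For each $j$, decompose $\{o_i: i<j,\ o_i\cap o_j\ne\emptyset\}$ in this way. For a canonical subset $C$, let $C^+$ be the set of boxes $o_j$ whose decomposition uses $C$. The products $C\times C^+$ partition the intersecting pairs $(o_i,o_j)$ with $i<j$, and each box belongs to $O(\lambda)$ sets $C^+$.

**The data structure.** For each canonical subset $U$ define
$$S(U):=\{C: C\cap U\ne\emptyset\},\qquad S^+(U):=\{C: C^+\cap U\ne\emptyset\}.$$
We store all these sets in the structure of Theorem 2. We also keep the non-empty lists $C\cap U$ and $C^+\cap U$ in a dictionary. A box occurs in $O(\lambda^2)$ lists, so both the lists and the sets have total size $O(n\lambda^2)$.

A query with a box $Q$ has two steps.

1. Decompose the set of boxes meeting $Q$ into canonical subsets.
2. For every ordered pair $U,V$ of these subsets, including $U=V$, compute $S(U)\cap S^+(V)$. For each $C$ in this intersection, report all pairs in $(C\cap U)\times(C^+\cap V)$.

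**Lemma 5.** *The procedure reports exactly the pairs of boxes that intersect inside $Q$, each once. If there are $k$ such pairs, then the set intersections computed in Step 2 have total size at most $k$.*

*Proof.* The boxes of a reported pair intersect each other and both meet $Q$, so they intersect inside $Q$. Conversely, let $o_i,o_j$ with $i<j$ intersect inside $Q$. The decomposition in Step 1 has a unique $U$ containing $o_i$ and a unique $V$ containing $o_j$, and there is a unique $C$ with $(o_i,o_j)\in C\times C^+$. The pair is reported for this triple $U,V,C$ and for no other. Finally, every $C\in S(U)\cap S^+(V)$ yields at least one reported pair. $\square$

**Theorem 3.** *Fix $d\ge1$, $0<\tau<1$ and $0<\gamma<\gamma_0(\tau)$. Any $n$ axis-aligned boxes in $\mathbb R^d$ can be stored such that the $k$ pairs intersecting inside an axis-aligned query box can be reported*

*(a) in $O(n^\tau+k\operatorname{polylog} n)$ time, using $O(n^{2-\tau-\gamma})$ storage; or*

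*(b) in $O(n^\tau+k)$ time, using $O(n^{2-\tau}/2^{(\log n)^\varepsilon})$ storage, where $\varepsilon>0$ is an absolute constant.*

*Proof.* Pad the family of sets to total size $N=\Theta(n\lambda^2)$, and apply Theorem 2 with $m=\lceil n^\tau/\lambda^2\rceil$. A query computes $O(\lambda^2)$ set intersections, of total size at most $k$ by Lemma 5. This gives both query bounds.

Since $N^2/m=O(n^{2-\tau}\lambda^6)$, the storage bounds hold up to a polylogarithmic factor. To absorb it, apply Theorem 2(a) with a slightly larger $\gamma$, and halve the constant $\varepsilon$ of Theorem 2(b). $\square$

### 4.2 Lines of two slopes

Consider $n$ horizontal lines $y=a$ with $a\in A$, and $n$ lines $y=x-b$ with $b\in B$. We assume that $A$ and $B$ consist of integers of absolute value $n^{O(1)}$. The intersections on a vertical line $x=q$ correspond to the pairs with $a+b=q$. Let $k(q)\le n$ be their number.

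De Berg et al. [4] asked whether this setting admits sublinear query time with subquadratic storage. For deciding whether $k(q)>0$, the answer is known to be positive [13, 15], by the function inversion method of Fiat and Naor [10]. That method also reports the pairs, but at a polynomial cost for each, as shown by Aronov et al. [3].

**Fact 3.** *Fix $0<\alpha<1$. Let $g$ map a domain of size $H$ to integers of $\operatorname{polylog} H$ bits, and be computable in $\operatorname{polylog} H$ time. With $H^{1-\alpha/3}\operatorname{polylog} H$ storage, the $k$ preimages of any value can be reported in $(k+1)H^\alpha\operatorname{polylog} H$ time.*

Lemma 4 lets us remove this cost. Take a power of two $t=\Theta(n^{1/4000})$. Call $q$ *heavy* if $k(q)>n/t$, and *light* otherwise. There are at most $nt$ heavy values, and we keep them in a dictionary.

**Light values.** We apply Fact 3 to $(a,b)\mapsto a+b$, with $H=n^2$ and $\alpha=1/16000$. Up to polylogarithmic factors, this uses $n^{2-1/24000}$ storage and answers a light query in $n^{1-1/8000}$ time.

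**Heavy values.** Here we use shifted sets, as in the reductions of [14]. Assign each heavy $q$ to the power of two $\kappa$ with $\kappa/4<k(q)\le\kappa/2$, so that $n/t<\kappa<4n$. Call a prime $p$ *good* for $q$ if at most $\kappa$ pairs satisfy $a+b\equiv q\pmod p$.

Let $\Pi:=C(n^2/\kappa)\log n$ for a large constant $C$; then $\Pi\ge n$. The interval $[\Pi,2\Pi]$ contains $\Omega(\Pi/\log n)$ primes, and only $O(1)$ of them divide a given non-zero number $a+b-q$. For a random prime from this interval, the expected number of congruent pairs with $a+b\ne q$ is therefore at most $\kappa/4$. By Markov's inequality the prime is good for $q$ with probability at least $1/2$. Hence, for each $\kappa$, there are $O(\log n)$ primes that include a good one for every value assigned to $\kappa$. We record $\kappa$ and such a prime with each heavy value.

For each chosen pair $\kappa,p$, let $s:=\lceil\sqrt p\,\rceil$ and form the sets
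$$A_u:=\{(a-u)\bmod p: a\in A\},\qquad B_v:=\{(sv-b)\bmod p: b\in B\}\qquad(0\le u,v<s).$$
For large $n$ there are $2s\ge\sqrt n\ge t^{1960}$ sets, each of size at most $n\le t\kappa$, and $\kappa\ge t^{114}w$. So Lemma 4 stores them in $O(p\kappa\ell^2/t)=O((n^2/t)\log^3n)$ words. We also store $A$ and $B$ grouped by residue modulo $p$.

Given a heavy $q$, write $q\bmod p=u+sv$ with $0\le u,v<s$. Then $a+b\equiv q$ if and only if $a-u\equiv sv-b$. Since $p$ is good, $A_u,B_v$ is an admissible pair. We report $A_u\cap B_v$, expand its elements into the at most $\kappa$ congruent pairs, and keep those with $a+b=q$. As $\kappa<4k(q)$, this takes $O(k(q)\operatorname{polylog} n)$ time.

There are $O(\log^2 n)$ chosen pairs $\kappa,p$, so we have proved the following.

**Theorem 4.** *Let $\delta=1/25000$. Any $n$ horizontal lines and $n$ lines of slope 1, with polynomially bounded integer intercepts, can be stored in $O(n^{2-\delta})$ words such that the $k$ pairs intersecting on a vertical query line can be reported in $O(n^{1-\delta}+k\operatorname{polylog} n)$ time.*

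## 5 Concluding remarks

We have shown that on the word RAM the $n^2/m$ trade-off is optimal neither for pairwise intersections of boxes nor for set intersection. Our exponents are small and the hidden constants are large, so the structures are not practical.

Other problems on the same curve benefit as well. One example is listing the documents, of total length $n$, that contain two query patterns. For each dyadic interval of the suffix array, store the set of documents occurring in it. After locating the patterns, a query needs $O(\log^2 n)$ set intersections. Theorem 2 then gives $O(n^{1.4998})$ storage for $O(\sqrt n+k\operatorname{polylog} n)$ further time, whereas Ferragina et al. [9] use $O(n^{3/2}\log n)$ storage for $O(\sqrt n+k)$.

Several questions remain open. Our polynomial saving costs polylogarithmic time per answer, and with constant time per answer our saving is subpolynomial. Achieving a polynomial saving with constant time per answer would separate the word RAM polynomially from the pointer machine on this problem. We also do not know whether near-linear storage permits query time $O(n^{1-\Omega(1)}+k\operatorname{polylog} n)$. Finally, our method does not cover balls in $\mathbb R^3$ or segments of arbitrary slopes, the other two settings raised in [4].

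## A Omitted proofs

**Lemma 1.** *There are sets $Z_1,\dots,Z_t\subseteq\{1,\dots,L\}$, each of size $56\ell$, such that $\sum_{a'\neq a}2^{|Z_a\cap Z_{a'}|}\le\nu$ for every $a$. They can be found in expected time polynomial in $t$.*

*Proof.* Split $\{1,\dots,L\}$ into $56\ell$ blocks of 36 elements. Choose $2t$ independent random sets, each containing one uniformly random element from every block. Two such sets agree in a block with probability $1/36$, independently over the blocks. Since $56\log_2(37/36)<2.22$, for $a\ne a'$ we get
$$\mathbb E\big[2^{|Z_a\cap Z_{a'}|}\big]=(37/36)^{56\ell}\le t^{2.22}.$$

Call $\sum_{a'\ne a}2^{|Z_a\cap Z_{a'}|}$ the *load* of $Z_a$. The expected total load is at most $4t^{4.22}$, so with probability at least $1/2$ the total load is at most $8t^{4.22}=t\nu$. We repeat the experiment until this happens. Then fewer than $t$ sets have load above $\nu$, and we keep $t$ of the others. Discarding sets cannot increase a load, so the sets we keep satisfy the lemma. $\square$
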